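\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\GL}{\mathrm{GL}_2(\Z)}
\newcommand{\Li}{\operatorname{Li}}

\begin{document}

\title[Quadratic irrationals with bounded Lagrange value]{Counting quadratic irrationals with bounded Lagrange value}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D(t)$ be the Hausdorff dimension of the set of irrationals with Lagrange value at most $t$. For every $t>3$ we prove that the number of classes of quadratic irrationals with Lagrange value at most $t$ and fundamental unit at most $X$ is $\Li(X^{2D(t)})+O(X^{2D(t)-\delta})$, where $\delta=\delta(t)>0$. This continues Zagier's count of Markov triples to all levels of the spectrum. We also prove that the sequences with Markov value at most $t$ carry a unique measure of maximal dimension. In general these sequences form a subshift which is neither transitive nor of finite type. We show that, outside a part of smaller dimension, its recurrent dynamics is a single full shift on countably many words.
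\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Lagrange spectrum}
The \emph{Lagrange value} of an irrational number $x$ is
$$\ell(x)=\limsup_{q\to\infty}\frac1{q\,\operatorname{dist}(qx,\Z)}.$$
It depends only on the class of $x$ under $\GL$. Its finite values form the \emph{Lagrange spectrum} $\mathcal L$.

\subsection{The Markov spectrum}
For a sequence $\omega=(\omega_i)_{i\in\Z}$ of positive integers put
$$\lambda_i(\omega)=[\omega_i;\omega_{i+1},\dots]+[0;\omega_{i-1},\omega_{i-2},\dots],\qquad m(\omega)=\sup_i\lambda_i(\omega).$$
The finite values of $m$ form the \emph{Markov spectrum} $\mathcal M\supset\mathcal L$. Below a level $t$, both spectra are governed by the subshift
$$\Sigma(t)=\{\omega: m(\omega)\le t\}.$$
The classical theory can be found in \cite{CF}.

\subsection{Structure of the spectra}
By Markov's theorem, the points of the spectra below $3$ are indexed by the positive solutions of $x^2+y^2+z^2=3xyz$. By the work of Hall and Freiman, both spectra contain $[4.5278\ldots,\infty)$, and Yamada \cite{Y} has recently found further intervals. Moreira \cite{M} proved that
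$$D(t)=HD(\ell^{-1}(-\infty,t])$$
is continuous, that it is positive for $t>3$, and that $\mathcal L\cap(-\infty,t)$ and $\mathcal M\cap(-\infty,t)$ have Hausdorff dimension $d(t)=\min\{1,2D(t)\}$. The value $d=1$ is first reached at $t_1=3.334384\ldots$ \cite{MMPV}.

The dynamics of $\Sigma(t)$ is less well understood than its dimension. It need not be transitive, and this is the source of the known points of $\mathcal M\setminus\mathcal L$ \cite{MM}. Moreira and Villamil \cite{MV} showed that near $3$ one part dominates: for small $\epsilon$, a subhorseshoe of $\Sigma(3+\epsilon)$ which does not connect with the fixed point $\overline1$ has dimension $O(1/|\log\epsilon|)$, which is less than $d(3+\epsilon)$. These works approximate $\Sigma(t)$ by subshifts of finite type. That determines growth exponents, but it does not give asymptotic formulas. The set $\Sigma(t)$ itself is of finite type only if $\mathcal M$ has a gap immediately to the right of $t$.

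\subsection{Periodic orbits}
The $\GL$-classes of real quadratic irrationals correspond to the periodic orbits of the shift. If $x$ has primitive period $w=w_1\dots w_n$, then $\ell(x)=m(\overline w)$. The spectral radius $\varepsilon(w)$ of $\prod_i\left(\begin{smallmatrix}w_i&1\\1&0\end{smallmatrix}\right)$ is the fundamental unit of the ring of multipliers of $\Z+\Z x$. Let
$$N_t(X)=\#\{\text{classes of quadratic irrationals with }\ell\le t\text{ and }\varepsilon\le X\}.$$
Geometrically, $N_t$ counts by length the closed modular geodesics which stay below height $t/2$, up to reflection.

Zagier \cite{Z} proved that $N_3(X)\sim c(\log X)^2$. With no bound on $\ell$, the count is the prime geodesic theorem for the modular surface \cite{S}. Low-lying geodesics are usually defined by a bound on the partial quotients, as in \cite{BK}. They then form a full shift, and the results of Parry and Pollicott \cite{PP} and Naud \cite{N} apply. For a general $t>3$, as far as we know, only the exponent $\lim\log N_t(X)/\log X=2D(t)$ was available, as a consequence of \cite{M}. Our first theorem gives the asymptotic formula at every level, with a power saving.

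\begin{theorem}\label{main1}
For every $t>3$ there is $\delta>0$ such that
$$N_t(X)=\Li\big(X^{2D(t)}\big)+O_t\big(X^{2D(t)-\delta}\big),$$
where $\Li(x)=\int_2^x du/\log u$. In particular, for $3<t\le t_1$,
$$N_t(X)\sim \frac{X^{d(t)}}{d(t)\log X}.$$
\end{theorem}

For a shift-invariant probability measure $\mu$, let $h(\mu)$ be its entropy and let $\chi(\mu)=2\int\log[\omega_0;\omega_1,\dots]\,d\mu$ be its Lyapunov exponent. Our second theorem says that $\Sigma(t)$ has exactly one measure of maximal dimension.

\begin{theorem}\label{main2}
Let $t>3$. Every invariant probability measure $\mu$ on $\Sigma(t)$ satisfies $h(\mu)\le D(t)\chi(\mu)$, and equality holds for exactly one $\mu$.
\end{theorem}

The proofs have three steps. In Section \ref{sec3} we show that whatever does not connect with the Sturmian sequences has dimension at most
\begin{equation}\label{beta}
\beta(t)=\frac{\log2}{\log\big(2+\frac5{t-3}\big)},
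\end{equation}
and that $\beta(t)<D(t)$. This is an explicit form, valid at all levels, of the main proposition of \cite{MV}, and it is the reason why the leading constant in Theorem \ref{main1} is $1$. As in \cite{MM,MV}, we insert a new continuation between two continuations of one past. The gaps of McShane's identity \cite{Mc,Sp} replace the combinatorial case analysis.

In Section \ref{sec4} we cut the sequences of $\Sigma(t)$ at positions where past and future become independent. The underlying observation, that few words have value very close to $t$, goes back to \cite{M}, and the construction is in the spirit of Buzzi \cite{B}. In Section \ref{sec5} we apply the method of Dolgopyat \cite{D} and Naud \cite{N} to the resulting infinite system. Its Gibbs measure need not be doubling, and we use a recurrence estimate instead, an idea found in \cite{TZ}.

We do not decide whether infinite transitive components of small dimension actually occur. In particular, Moreira's question on the monotonicity of the local dimension of $\mathcal L$ on $\mathcal L'$ (see \cite{M,EMM}) is not settled here.

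\section{Preliminaries}

\subsection{Words and their exponents}
For a word $w=w_1\dots w_n$ of positive integers, write $|w|=n$ and $w^*=w_n\dots w_1$. Put
$$g_w(z)=[0;w_1,\dots,w_{n-1},w_n+z],\qquad I(w)=g_w([0,1]),\qquad \rho(w)=q_w^{-2},$$
where $q_w$ is the denominator of $g_w(0)$, and $\rho(\emptyset)=1$. On $[0,1]$ we have $|g_w'(z)|=\rho(w)(1+[0;w^*]z)^{-2}$. With $\varphi=(1+\sqrt5)/2$, we use freely that $\rho(w^*)=\rho(w)$ and
\begin{gather*}
\tfrac14\rho(u)\rho(w)\le\rho(uw)\le\rho(u)\rho(w),\qquad
\tfrac12\rho(w)\le|I(w)|\le\rho(w)\le\varphi^{2-2|w|}.
\end{gather*}
The derivative of $g_w$ at its fixed point in $[0,1]$ is $(-1)^{|w|}\varepsilon(w)^{-2}$. Hence $\rho(w)/4\le\varepsilon(w)^{-2}\le\rho(w)$.

The \emph{exponent} of a family of words is the abscissa of convergence of $\sum\rho(w)^s$. The exponent of a family of periodic orbits is that of their primitive periods. Moreira \cite{M} proved that $D(t)$ is also the box dimension of $\{[0;\omega_1,\omega_2,\dots]:\omega\in\Sigma(t)\}$. Equivalently, the set $\mathcal F_t$ of finite factors of $\Sigma(t)$ has exponent $D(t)$. For $t'<t$ there is a subshift of finite type between $\Sigma(t')$ and $\Sigma(t)$, and the factors and the periodic orbits of such a subshift have the same exponent. Since $D$ is continuous,
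\begin{equation}\label{perexp}
\text{the periodic orbits of $\Sigma(t)$ have exponent $D(t)$.}
\end{equation}

\subsection{Shadows}
For distinct irrationals $x,y$ and $v=p/q\in\mathbb Q\cup\{\infty\}$ in lowest terms, put
$$\lambda(v;x,y)=\frac{|x-y|}{|qx-p|\,|qy-p|},\qquad m(x,y)=\sup_v\lambda(v;x,y).$$
These quantities are symmetric in $x,y$ and invariant under $\GL$. Every pair $(x,y)$ is equivalent to a pair $(-[0;\omega_{-1},\dots],[\omega_0;\omega_1,\dots])$, and then $m(x,y)=m(\omega)$ \cite{CF}. By Serret's theorem, the left and right tails of $\omega$ are determined by the classes of $x$ and $y$.

Fix $x$ and put $\Phi(y)=1/(y-x)$ and $n_v=|qx-p|$. Then
\begin{equation}\label{shadow}
\lambda(v;x,y)=\frac1{n_v^2\,|\Phi(y)-\Phi(v)|}.
\end{equation}
So $m(x,y)\le t$ means that $\Phi(y)$ avoids, for every $v$, the \emph{shadow} of $v$: the open interval with center $\Phi(v)$ and radius $1/(tn_v^2)$. For $v\ne v'$ we have $|\Phi(v)-\Phi(v')|\ge1/(n_vn_{v'})$. Applying an element of $\GL$ changes $\Phi$ by an affine map and multiplies all the $n_v$ by a common factor.

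\subsection{Sequences in $\Sigma(3)$}
Let $a=22$ and $b=11$. We need the following classical facts on words in the letters $a,b$; see \cite[Chapter 2]{Lo} and \cite{R}.
\begin{itemize}
\item Every bi-infinite balanced word belongs to $\Sigma(3)$.
\item Let $\mathcal S$ be the closure of the set of characteristic Sturmian words. For $c\in\mathcal S$, the word $c^*ba\,c$ is balanced.
\item In the lexicographic order, the extreme elements of $\mathcal S$ are $\overline a$ and $\overline b$. Its pairs of consecutive elements are the two limits at a rational slope, namely $\overline{\pi ab}$ and $\overline{\pi ba}$, where the palindrome $\pi$ is the central word of that slope.
\end{itemize}
Let $u_t(q)=\frac12\big(t-\sqrt{t^2-4/q^2}\big)$ be the smaller root of $u(t-u)=q^{-2}$, and define the closed set
$$\mathcal K=\{n\pm[0;1,1,c]: n\in\Z,\ c\in\mathcal S\}.$$
The next lemma is a form of McShane's description of the simple geodesics leaving a cusp \cite{Mc,Sp}.

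\begin{lemma}\label{gaps}
If $x\in\mathcal K$, then $m(x,x\pm3)\le3$. Every component of $\R\setminus\mathcal K$ has a rational center $p/q$ and radius $u_3(q)$, and every integer is such a center.
\end{lemma}

\begin{proof}
We use the identity $[0;1,1,z]+[0;2,z]=1$. If $x=-[0;1,1,c]$, then $x+3=[2;2,c]$, so $m(x,x+3)=m(c^*ba\,c)\le3$. The first claim follows by symmetry and invariance.

The words $\overline b$ and $\overline a$ give the gaps $(-\varphi^{-2},\varphi^{-2})$ and $(\sqrt2-1,2-\sqrt2)$, which have the stated form. Up to symmetry, any other gap has endpoints $x_1=[0;1,1,\overline{\pi ab}]$ and $x_2=[0;1,1,\overline{\pi ba}]$. The number $v=p/q=[0;1,1,\pi,2]=[0;1,1,\pi,1,1]$ is a convergent of both, and $x_1<v<x_2$. The formula for the error of a convergent gives
$$\frac1{q^2(v-x_1)}=(2+x_1)+(1-v),\qquad \frac1{q^2(x_2-v)}=(3-x_2)+v.$$
Hence $v-x_1=x_2-v=u_3(q)$.
\end{proof}

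The following lemma is essentially \cite[Proposition 3.7]{MV}.

\begin{lemma}\label{chain}
Let $u,u'$ be factors of Sturmian words, each with $n$ letters. Some word begins with $u$, ends with $u'$, and has all its factors of $n$ letters in $\mathcal F_3$.
\end{lemma}

\begin{proof}
The mechanical words of a fixed slope form a minimal subshift, so any two of its factors can be joined within it. A mechanical word with generic intercept keeps its first $n$ letters when the slope is changed slightly. Thus each slope shares a factor of $n$ letters with all nearby slopes. The lemma follows because the interval of slopes is connected.
\end{proof}

\section{Dimension of the sets that do not connect with $\Sigma(3)$}\label{sec3}

We call an irrational number $x$ \emph{$t$-connected} if $m(x,y)\le t$ for some $y$ equivalent to a point of $\mathcal K$. This property depends only on the class of $x$.

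\begin{proposition}\label{key}
Let $t>3$. If $x$ is not $t$-connected, then $E=\{y:m(x,y)\le t\}$ has Hausdorff dimension at most $\beta(t)$.
\end{proposition}

\begin{proof}
Write $\epsilon=t-3$ and $\kappa=u_3(1)-u_t(1)$. Differentiating in $t$ and in $q^{-2}$ gives
$$u_3(q)-u_t(q)\le\kappa\le\min\{0.18\,\epsilon,\ 0.382\}\qquad(q\ge1).$$
Consequently
\begin{equation}\label{room}
(3+\kappa)(1+\kappa t/4)\le t.
\end{equation}
Indeed, the left side is at most $3+5.25\kappa$ if $t\le5$, and at most $3.382+0.323\,t$ if $t\ge5$.

Let $J$ be a compact interval with distinct endpoints in $\Phi(E)$. We show that a definite part of $J$ lies in a single shadow. Among the $v$ with $\Phi(v)\in J$, choose one with $n_v$ minimal, and move it to $\infty$ by an element of $\GL$. Then $0\in J=[\Phi(y_-),\Phi(y_+)]$, where $y_-<x<y_+$ and $|y_\pm-x|\le t$. The two integers next to $x$ have $n_v<1=n_\infty$, so minimality gives
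$$y_-<\lfloor x\rfloor<\lceil x\rceil<y_+.$$
For an integer $v$ between $x$ and $y$ we have $\lambda(v;x,y)\ge4/|x-y|$. Hence $|y_\pm-x|\ge4/t$.

We claim that some $x_0\in\mathcal K$ satisfies $|x-x_0|\le\kappa$. Suppose that $x\notin\mathcal K$. Let $p/q$ be the center of the gap containing $x$, and let $u=|x-p/q|$. Since $p/q\in[\lfloor x\rfloor,\lceil x\rceil]$, it lies between $x$ and one of $y_\pm$, say $y$. Then
$$t\ge\lambda(p/q;x,y)=\frac{|x-y|}{q^2u(|x-y|-u)}\ge\frac t{q^2u(t-u)}.$$
So $u_t(q)\le u<u_3(q)$, and the nearer endpoint of the gap serves as $x_0$.

Next let $y$ be either of the points $x_0\pm3\in\mathcal K$, and suppose that $\Phi(y)\in J$. If $\Phi(v)\notin J$, then \eqref{shadow} gives $\lambda(v;x,y)\le\max_\pm\lambda(v;x,y_\pm)\le t$. If $\Phi(v)\in J$, then $|v-x|\ge4/t$, and by Lemma \ref{gaps} and \eqref{room},
$$\lambda(v;x,y)=\lambda(v;x_0,y)\,\frac{|y-x|}3\,\frac{|v-x_0|}{|v-x|}\le(3+\kappa)(1+\kappa t/4)\le t.$$
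Here the last fraction is read as $1$ when $v=\infty$. Thus $m(x,y)\le t$, contrary to the hypothesis.

It follows that $J$ lies between $\Phi(x_0-3)$ and $\Phi(x_0+3)$, so $|J|\le6/(9-\kappa^2)$. On the other hand, $J$ contains the shadow $(-1/t,1/t)$ of $\infty$. Therefore $J\cap\Phi(E)$ is covered by two intervals $J_1,J_2$, possibly degenerate, with endpoints in $\Phi(E)$ and
$$|J_1|+|J_2|\le\gamma|J|,\qquad\gamma=1-\frac{9-\kappa^2}{3t}.$$
We have
$$\frac2\gamma-2=\frac{6-2\kappa^2/3}{\epsilon+\kappa^2/3}\ge\frac{5.9}{1.03\,\epsilon}>\frac5\epsilon.$$
By concavity, $|J_1|^\beta+|J_2|^\beta\le2(\gamma/2)^\beta|J|^\beta\le|J|^\beta$ for $\beta=\beta(t)$. Iterating, we obtain arbitrarily fine covers of $J\cap\Phi(E)$ with bounded $\beta$-sums.
\end{proof}

\begin{lemma}\label{compare}
For every $t>3$ we have $\beta(t)<D(t)$.
\end{lemma}

\begin{proof}
Write $\epsilon=t-3$ and $\beta=\beta(t)$.

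\textbf{i)} $t\le3.34$. Then $\beta<1/4$. Let $k\ge2$ be the least integer with $|I(1^k)|\le\epsilon$. Then $F_kF_{k+1}=|I(1^{k-1})|^{-1}<1/\epsilon$, where $F_j$ are the Fibonacci numbers. Consider concatenations of the blocks $221^j$ with $j\ge k$. At a digit $1$ the value $\lambda_i$ is less than $3$. At a digit $2$ it is $3$ plus the difference of two points of $I(1^k)$. So these concatenations belong to $\Sigma(t)$.

The map $g_{221^j}$ preserves $[0,1/2]$, and its derivative there has modulus at least $Q_j^{-2}$, where $Q_j=6F_{j+1}+\frac72F_j$. We have $Q_k^2\le121F_kF_{k+1}$, and $Q_{j+1}^2\le2.7\,Q_j^2$ for $j\ge2$. Since $(\epsilon/5)^\beta>1/2$,
$$\sum_{j\ge k}Q_j^{-2\beta}\ge\frac{(\epsilon/121)^\beta}{1-2.7^{-\beta}}\ge\frac{24.2^{-1/4}}{2(1-2.7^{-1/4})}>1.$$
So the finite concatenations of these blocks have exponent greater than $\beta$.

\textbf{ii)} $3.34\le t\le10$. If $t\le5$, then $\beta<1/2\le D(t)$, because $t>t_1$ \cite{MMPV}. If $t\ge5$, then $\beta<0.7<D(t)$, because $\{1,2,3\}^\Z\subset\Sigma(t)$ and the continued fractions with digits in $\{1,2,3\}$ have dimension $0.7056\ldots$ \cite{H}.

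\textbf{iii)} $t\ge10$. Let $k=\lfloor t\rfloor-2\ge8$, so that $\{1,\dots,k\}^\Z\subset\Sigma(t)$ and $\epsilon<k$. In any $I(w)$, the points whose next digit is at most $k$ have relative measure at least $k/(k+2)$. Hence, for $s<1$,
$$\sum_{w\in\{1,\dots,k\}^n}\rho(w)^s\ge(1+2/k)^{-n}\varphi^{2(n-1)(1-s)}.$$
This gives $1-D(t)\le\log(1+2/k)/\log\varphi^2<1.1\log(1+2/k)$. Put $y=\log(1+2.5/k)$. Then $y\ge1.1\log(1+2/k)$ and $y+\log2<1$, so $1-\beta\ge y/(y+\log2)>y>1-D(t)$.
\end{proof}

For a finite set $B$ of words, let $K(B)$ be the set of numbers $[0;w_1w_2\dots]$ with all $w_i\in B$. Let $B^*=\{w^*:w\in B\}$.

\begin{corollary}\label{connect}
Let $B_1,B_2$ be finite sets of words such that $\sup m<t$ on $B_1^\Z\cup B_2^\Z$. Suppose that $K(B_1)$ and $K(B_2^*)$ have dimension greater than $\beta(t)$. Then there is $\omega$ with $m(\omega)<t$ whose left tail is a concatenation of words of $B_1$ and whose right tail is a concatenation of words of $B_2$.
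\end{corollary}

\begin{proof}
Choose $t'\in(3,t)$ with $B_1^\Z\cup B_2^\Z\subset\Sigma(t')$, and let $x$ correspond to a left-infinite concatenation of words of $B_1$. Since $\beta(t')<\beta(t)$, Proposition \ref{key} shows that $x$ is $t'$-connected. So some sequence of $\Sigma(t')$ has its left tail in $B_1$ and ends with a tail of a word of $\mathcal S$. By transposition, some sequence of $\Sigma(t')$ begins with the transpose of such a tail and has its right tail in $B_2$.

Join the two sequences by Lemma \ref{chain}. Every block of $n$ digits of the resulting sequence $\omega$ lies in $\mathcal F_{t'}$, so $m(\omega)<t$ if $n$ is large.
\end{proof}

\section{Critical words and free positions}\label{sec4}

From now on we fix $t>3$ and write $D=D(t)$. All sequences have digits at most $A=\lfloor t\rfloor$, and constants may depend on $t$.

\subsection{Critical words}
A word of length $2r+1$ has \emph{radius} $r$. It is \emph{safe} if $\lambda_0(\omega)<t$ for every $\omega$ which shows this word on $[-r,r]$. A word of $\mathcal F_t$ of odd length which is not safe is \emph{critical}. Given $N\ge1$, a word $w\in\mathcal F_t$ is \emph{bad} if it contains disjoint critical subwords, each of radius at least $N$, of total length at least $|w|/8$.

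\begin{lemma}\label{bad}
If $N$ is large, the bad words have exponent less than $D$.
\end{lemma}

\begin{proof}
Choose $\eta\in(0,D/2)$ with $(A+1)^{4\eta}\le\varphi^{D/64}$, and let $s=D-\eta$. Since $\rho(w)\ge(A+1)^{-2|w|}$ and $\sum_{\mathcal F_t}\rho^{D+\eta}<\infty$,
$$\sum_{w\in\mathcal F_t,\ |w|=l}\rho(w)^s\le C\varphi^{Dl/64}.$$

Let $ucw$ be critical, where $c$ is a digit and $|u|=|w|=r$. Then $t\in c+I(u^*)+I(w)$. Given $c$ and $w$, at most four words $u$ with $\rho(u)\ge\rho(w)$ satisfy this condition, because the intervals $I(u^*)$ have disjoint interiors and length at least $|I(w)|/2$. Also $\rho(ucw)\le\varphi^{2-2r}\rho(w)$. The case $\rho(u)\le\rho(w)$ is symmetric. After increasing $C$, we get
$$\sum_{w\text{ critical},\ |w|=l}\rho(w)^s\le C\varphi^{Dl/64}\varphi^{-Dl/2}.$$

In a bad word of length $n$, the chosen critical subwords are located by their $j\le n/N$ endpoints, and they cut the word into $j+1$ pieces. Therefore
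$$\sum_{w\text{ bad},\ |w|=n}\rho(w)^s\le\varphi^{Dn/64-Dn/16}\sum_{j\le n/N}\binom njC^{j+1}.$$
The last sum is at most $C(eNC)^{n/N}$, which is at most $C\varphi^{Dn/64}$ for large $N$. The resulting bound is summable in $n$.
\end{proof}

We fix such an $N$. We shall use that any finite family of intervals has a disjoint subfamily covering at least half of its union.

\subsection{Free positions}
A position $n$ of a sequence $\omega$ is \emph{free} if, for every $i\in\Z$, the subword with center $i$ and radius $N+|i-n|$ is safe. Equivalently, every subword of odd length which covers $[n-N,n+N]$ is safe. A sequence with a free position has $\lambda_i<t$ for all $i$.

\begin{lemma}\label{splice}
Suppose that $\omega$ and $\omega'$ agree on $[-N,N]$ and that $0$ is free in both. Let $\omega''$ agree with $\omega$ on $(-\infty,N]$ and with $\omega'$ on $[-N,\infty)$. Then $\omega''$ has the same free positions as $\omega$ in $(-\infty,0]$, and the same as $\omega'$ in $[0,\infty)$.
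\end{lemma}

\begin{proof}
The subword with center $i$ and radius $N+|i|$ lies in $(-\infty,N]$ if $i\le0$, and in $[-N,\infty)$ if $i\ge0$. So $0$ is free in $\omega''$.

Let $n<0$, and consider the subword with center $i$ and radius $N+|i-n|$. If $|i-n|\ge|i|$, it is safe in both $\omega$ and $\omega''$. Otherwise $i<0$ and the subword lies in $(-\infty,N]$, where the two sequences agree. The case $n>0$ is symmetric.
\end{proof}

We define a directed graph $G$ with finitely many vertices and countably many edges. The vertices are the words $\omega_{[-N,N]}$, where $0$ is free in $\omega$. The edges are the words $\omega_{[-N,n+N]}$, where $0$ and $n>0$ are consecutive free positions of $\omega$. Such an edge goes from $\omega_{[-N,N]}$ to $\omega_{[n-N,n+N]}$, and its \emph{label} is $\omega_{[0,n)}$. The label of a path is the concatenation of the labels of its edges.

By Lemma \ref{splice}, every finite path is realized by a sequence in which its junctions are free. Freeness is a closed condition, so the same holds for bi-infinite paths. Lemma \ref{splice} also shows that, if $0$ and $n$ are free, then $\omega_{[-N,n+N]}$ determines the free positions in $[0,n]$. Hence a finite path is determined by its label and its end vertices, and the free positions of the sequence given by a bi-infinite path are exactly its junctions. In particular, the primitive cycles of $G$ correspond bijectively to the periodic orbits with a free position.

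\begin{lemma}\label{tails}
The labels of the edges of $G$ have exponent less than $D$. So do the periodic orbits of $\Sigma(t)$ with no free position.
\end{lemma}

\begin{proof}
Let $0$ and $n\ge2$ be consecutive free positions. For $0<j<n$, some critical subword covers $[j-N,j+N]$. It covers neither $[-N,N]$ nor $[n-N,n+N]$, so it lies in $[1-N,n+N-1]$. Thus $\omega_{[1-N,n+N-1]}$ is a union of critical subwords of radius at least $N$, and is therefore bad. It differs from the label by a bounded number of digits, so Lemma \ref{bad} applies.

Now let $\omega\in\Sigma(t)$ have large period $n$ and no free position. The critical subwords of radius at least $N$ cover $\Z$. If one has radius at least $n/8$, shrink it to radius $\lfloor n/8\rfloor$; a period containing it is bad. Otherwise, those which meet the middle third of a given period lie inside that period, and again the period is bad.
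\end{proof}

\subsection{The main component}
The exponent of a strongly connected component of $G$ is that of the labels of its paths, so it is at most $D$. The loops at any vertex of the component have the same exponent, since each path can be completed to such a loop by adding paths from a finite list.

\begin{proposition}\label{code}
There are a vertex $V$ of $G$ and $\eta\in(0,D)$ with the following properties, where $\mathcal B$ is the set of labels of the first return loops at $V$.
\begin{enumerate}
\item The finite concatenations of words of $\mathcal B$ have exponent $D$.
\item $\sum_{w\in\mathcal B}\rho(w)^{D-\eta}<\infty$.
\item The paths which stay in one component and avoid $V$ have exponent less than $D-\eta$. So do the periodic orbits of $\Sigma(t)$ which do not come from cycles through $V$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{perexp} and Lemma \ref{tails}, some component $\mathcal C$ has exponent $D$. We first show that every other component has exponent at most $\beta(t)$, which is less than $D$ by Lemma \ref{compare}.

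Let $V_1,V_2$ be vertices whose components have exponent greater than some $s>\beta(t)$. The sum of $\rho^s$ over the loops at $V_i$ with label of length $n$ is unbounded in $n$. So there is a finite set $B_i$ of such labels, all of one length, with $\sum_{B_i}(\rho/4)^s>1$. Then $K(B_i)$ and $K(B_i^*)$ have dimension at least $s$. By compactness, $\sup m<t$ on $B_i^\Z$.

Let $\omega$ be given by Corollary \ref{connect}. Since $m(\omega)<t$, all its subwords of sufficiently large radius are safe. Whether a position of $\omega$ is free therefore depends only on a neighborhood of bounded size. So the junctions far out in the two tails are free, and $\omega$ gives a path from $V_1$ to $V_2$. By symmetry, $V_1$ and $V_2$ lie in the same component.

Fix a vertex $V$ of $\mathcal C$. Then (1) holds. Moreover $\sum_{\mathcal B}(\rho/4)^D\le1$, since otherwise the loops at $V$ would have exponent greater than $D$.

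Let $W_k(s)$ be the sum of $\rho^s$ over the paths of $k$ edges in $\mathcal C$ which avoid $V$. It is submultiplicative in $k$. By Lemma \ref{tails}, it is finite and continuous for $s$ near $D$. Each of these paths extends to a first return loop by adding shortest paths from and to $V$, so $\sum_kW_k(D)<\infty$. Hence $W_k(D)<1$ for some $k$, and therefore $\sum_kW_k(s)<\infty$ for some $s<D$.

A first return loop consists of at most two edges and a possibly empty path avoiding $V$. Together with Lemma \ref{tails}, this gives (2) and (3) for small $\eta$.
\end{proof}

\section{The transfer operator}\label{sec5}

Write $s=\sigma+i\tau$. For $\sigma>D-\eta$ define
$$\mathcal T_sf(z)=\sum_{w\in\mathcal B}j_w(z)^sf(g_w(z)),\qquad j_w(z)=\rho(w)(1+[0;w^*]z)^{-2}.$$

\subsection{The determinant}
We follow Mayer \cite{Ma}. Every $g_w$ maps the disc $\Omega=\{|z-1|<3/2\}$ into $\{|z-1|\le1\}$, and $\operatorname{Re}(1+[0;w^*]z)\ge1/2$ on $\Omega$. So, on the Hardy space $H^2(\Omega)$, the operator $\mathcal T_s$ is the restriction to $\{|z-1|<5/4\}$ followed by an operator of norm at most $e^{C(1+|s|)}$. The restriction has singular values $(5/6)^k$. Hence $\Delta(s)=\det(1-\mathcal T_s)$ is holomorphic for $\sigma>D-\eta$, and
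\begin{equation}\label{growth}
\log|\Delta(s)|\le C(1+|s|)^2.
\end{equation}
For $\sigma>D$, the trace formula for weighted composition operators gives the absolutely convergent expansion
\begin{equation}\label{trace}
-\log\Delta(s)=\sum_{n\ge1}\frac1n\sum_{w\in\mathcal B^n}\frac{\varepsilon(w)^{-2s}}{1-(-1)^{|w|}\varepsilon(w)^{-2}}.
\end{equation}

We also let $\mathcal T_s$ act on functions on $\mathcal B^{\mathbb N}$, by $\mathcal T_sf(x)=\sum_wj_w(\hat x)^sf(wx)$, where $\hat x=[0;x_1x_2\dots]$. We write $j_w(x)$ for $j_w(\hat x)$. The map $f\mapsto f(\hat x)$ is injective on $H^2(\Omega)$ and intertwines the two actions.

We use the Ruelle--Perron--Frobenius theorem for summable H\"older potentials on a countable full shift \cite[Chapter 2]{MU}. By Proposition \ref{code}, the pressure $P(\sigma)$ of $\sigma\log j$ is finite near $D$, and $P(D)=0$. The theorem gives the following.
\begin{itemize}
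\item On bounded H\"older functions, $e^{P(\sigma)}$ is a simple isolated eigenvalue of $\mathcal T_\sigma$, and $P'(D)<0$.
\item The function $h_0=\lim\mathcal T_D^n1$ is bounded away from $0$ and $\infty$.
\item There is a unique equilibrium state $\nu$ for $D\log j$. The measure of a cylinder $[w]$ is comparable with $\rho(w)^D$.
\item Put $p_w(x)=j_w(x)^Dh_0(wx)/h_0(x)$ and $\mathcal Pf=\sum_wp_wf(w\,\cdot)$. Then $\mathcal P1=1$, and $\mathcal P$ is the adjoint of composition with the shift in $L^2(\nu)$.
\end{itemize}
The inner sums in \eqref{trace} are bounded below at $s=D$, so $\Delta(D)=0$. By the first item, this zero is simple.

\subsection{Cancellation}
Let $d(x,y)$ be the value of $\rho$ on the longest common prefix of $x,y\in\mathcal B^{\mathbb N}$. Then
\begin{equation}\label{metric}
\begin{gathered}
|\hat x-\hat y|\le d(x,y),\qquad d(wx,wy)\le\rho(w)d(x,y),\\
|\log j_w(x)-\log j_w(y)|\le2d(x,y).
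\end{gathered}
\end{equation}
In particular, $h_0$ and the functions coming from $H^2(\Omega)$ are Lipschitz for $d$.

\begin{proposition}\label{dolg}
There is $\delta>0$ such that, if $|\sigma-D|\le\delta$ and $|\tau|\ge100$, then the only Lipschitz function $f$ with $\mathcal T_sf=f$ is $f=0$.
\end{proposition}

\begin{proof}
We may assume that $0<\sigma<1$. Take two distinct words $u_0,u_1\in\mathcal B$. Their bi-infinite repetitions are distinct periodic sequences, so they differ on both sides of the origin. Hence there is $c\in(0,1)$ such that, for all large $n_0$, the words $w_i=u_i^{n_0}$ satisfy
\begin{equation}\label{sep}
\operatorname{dist}(I(w_0),I(w_1))\ge c,\qquad\big|[0;w_0^*]-[0;w_1^*]\big|\ge c.
\end{equation}
In this proof we replace the alphabet $\mathcal B$ by $\mathcal B^{n_0}$, and change $d$, $\mathcal T_s$, $\mathcal P$ and the shift $T$ accordingly. For large $n_0$, every letter then has $\rho(w)\le\theta:=10^{-4}c^2$.

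Put $L(w)=-\log\rho(w)$. The conditional probability of a letter $w$, given the preceding letters, lies between $C_0^{-1}\rho(w)^D$ and $C_0\rho(w)^D$. By Proposition \ref{code}(2), we can fix $K$ with
\begin{equation}\label{chooseK}
1+C_0\sum_{L(w)>K}\rho(w)^{D-\eta}\le e^{\eta/8}.
\end{equation}
Let $\mathcal U$ be the set of words $u$ in our alphabet which satisfy $|\tau|\rho(u)\le1/100$, have no proper prefix with this property, and end with a letter with $L\le K$. Their cylinders are disjoint, and $|\tau|\rho(u)\ge r_0:=e^{-K}/400$.

We say that a bounded function $H>0$ \emph{controls} $f$ if, with $d=d(x,y)$,
\begin{enumerate}
\item[(a)] $|f|\le H$;
\item[(b)] $H(y)\le e^{10|\tau|d}H(x)$ for all $x,y$;
\item[(c)] $|f(x)-f(y)|\le10|\tau|d\,H(x)$ whenever $|\tau|d\le1/100$.
\end{enumerate}
A large constant $H_0$ controls $f$.

\smallskip
\textbf{Step 1: improving the control.} Let $H$ control $f$. We claim that for each $u\in\mathcal U$ one can choose $i,l\in\{0,1\}$ so that the following holds. Put $\chi_{w_i}=1-\kappa$ on $[uw_l]$, and $\chi_w=1$ in all other cases. Then
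$$H'(x)=\sum_w\chi_w(x)j_w(x)^\sigma H(wx)$$
controls $f$. Here
$$\alpha=\frac{c^2r_0}{20},\qquad\kappa=\min\Big\{\frac{1-\cos\alpha}8,\ \frac{r_0\rho(w_0)}4,\ \frac{r_0\rho(w_1)}4\Big\}$$
do not depend on $s$.

Properties (b) and (c) hold for any choices. If $\chi_w(x)\ne\chi_w(y)$, then $|\tau|d\ge\kappa$. So, by \eqref{metric}, the logarithm of each term of $H'$ changes by at most $(2|\tau|+2+10\theta|\tau|)d$, which gives (b). If $|\tau|d\le1/100$, then $|j_w(x)^s-j_w(y)^s|\le3|\tau|d\,j_w(x)^\sigma$. From $f=\mathcal T_sf$ we get
$$|f(x)-f(y)|\le4|\tau|d\sum_wj_w(x)^\sigma H(wx)\le10|\tau|d\,H'(x),$$
which is (c).

To obtain (a), fix $u\in\mathcal U$ and put $r=|\tau|\rho(u)\in[r_0,1/100]$. Let $z_i=j_{w_i}^sf(w_i\,\cdot)$ and $Z_i=j_{w_i}^\sigma H(w_i\,\cdot)$. It suffices to find $i,l$ with
\begin{equation}\label{gain}
|z_0+z_1|\le Z_0+Z_1-\kappa Z_i\quad\text{on }[uw_l].
\end{equation}
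If $|z_i|\le Z_i/2$ at some point of $[u]$, then (b) and (c) give $|z_i|\le\frac34Z_i$ on all of $[u]$, and \eqref{gain} follows.

Otherwise $|z_i|>Z_i/2$ on $[u]$ for both $i$. By (c), the argument of $f(w_i\,\cdot)$ then varies by at most $40\theta r$ on $[u]$. By \eqref{sep}, the function $\psi=\log(j_{w_0}/j_{w_1})$ satisfies $c/2\le|\psi'|\le2$ on $[0,1]$. For $x\in[uw_0]$ and $y\in[uw_1]$ we have $c\rho(u)/4\le|\hat x-\hat y|\le\rho(u)$, so
$$c^2r/8\le|\tau|\,|\psi(\hat x)-\psi(\hat y)|\le2r.$$
The arguments of $z_0/z_1$ at $x$ and at $y$ thus differ by at least $c^2r/8-80\theta r\ge2\alpha$ modulo $2\pi$. Hence, throughout one of the two cylinders $[uw_l]$, the angle between $z_0$ and $z_1$ is at least $\alpha$. There
$$|z_0+z_1|\le|z_0|+|z_1|-\tfrac12(1-\cos\alpha)\min(|z_0|,|z_1|).$$
The ratio $Z_0/Z_1$ varies by a factor less than $2$ on $[u]$, so one index $i$ has $Z_i\le2Z_{1-i}$ on all of $[u]$. Then $\min(|z_0|,|z_1|)\ge Z_i/4$, which proves \eqref{gain}.

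\smallskip
\textbf{Step 2: iteration.} Starting from $H_0$, Step 1 gives functions $H_1,H_2,\dots$ which control $f$. Let $E_k$ be the union of the cylinders $[uw_l]$ used in passing from $H_k$ to $H_{k+1}$. By the Cauchy--Schwarz inequality,
\begin{align*}
(H_{k+1}/h_0)^2&\le\Big(\sum_wp_wj_w^{2(\sigma-D)}\chi_w^2\Big)\,\mathcal P\big((H_k/h_0)^2\big)\\
&\le e^{\epsilon}(1-\kappa_1\mathbf 1_{E_k})\,\mathcal P\big((H_k/h_0)^2\big).
\end{align*}
Here $\kappa_1\in(0,1)$ is independent of $s$. By Proposition \ref{code}(2), we can take $\epsilon=\epsilon(\delta)$ tending to $0$ with $\delta$. Using the adjoint relation repeatedly, we find
\begin{equation}\label{iterate}
\int|f/h_0|^2d\nu\le C_fe^{\epsilon n}\int\prod_{k=0}^{n-1}\big(1-\kappa_1\mathbf 1_{E_k}(T^kx)\big)\,d\nu(x).
\end{equation}

\smallskip
\textbf{Step 3: recurrence.} For $0\le k<n$, let $m_k$ be the least $m$ with $|\tau|\rho(x_{k+1}\dots x_m)\le1/100$. If $n$ is large in terms of $\tau$, then $m_k\le2n$. If $m_k=m_{k'}=m$ with $k<k'$, then $\rho(x_{k+1}\dots x_{m-1})>\rho(x_{k'+1}\dots x_m)$, and so $\theta^{k'-k}>\rho(x_m)/4$. Thus each value $m$ is taken at most $L(x_m)$ times.

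Call $m$ a \emph{trial} if $m=m_k$ for some $k<n$ and $L(x_m)\le K$. If there are $R$ trials, then
$$n\le KR+\sum_{m\le2n}L(x_m)\mathbf 1_{L(x_m)>K}.$$
By \eqref{chooseK} and Markov's inequality, the last sum exceeds $n/2$ with probability at most $e^{-\eta n/2}e^{2n\eta/8}=e^{-\eta n/4}$. Outside this event, $R\ge n/(2K)$.

Whether $m$ is a trial is decided by $x_1,\dots,x_m$. If it is, take the least $k$ with $m_k=m$. Then $x_{k+1}\dots x_m\in\mathcal U$, and one prescribed value $x_{m+1}\in\{w_0,w_1\}$ gives $T^kx\in E_k$. This \emph{success} has conditional probability at least $p=C_0^{-1}\min_i\rho(w_i)^D$. If $S$ is the number of successes, conditioning successively gives
$$\int(1-\kappa_1)^S(1-p\kappa_1)^{-R}\,d\nu\le1.$$
So the integral on the right of \eqref{iterate} is at most $e^{-\eta n/4}+(1-p\kappa_1)^{n/(2K)}$. These rates do not depend on $s$. For small $\delta$, the right side of \eqref{iterate} therefore tends to $0$ as $n\to\infty$. Since $\nu$ has full support, $f=0$.
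\end{proof}

\begin{corollary}\label{strip}
For some $\delta\in(0,\eta)$, the only zero of $\Delta$ with $\sigma\ge D-\delta$ is the simple zero at $D$.
\end{corollary}

\begin{proof}
There are no zeros with $\sigma>D$, by \eqref{trace}. A zero of $\Delta$ gives a nonzero Lipschitz function $f$ with $\mathcal T_sf=f$. Since zeros are isolated, Proposition \ref{dolg} leaves only the points $s=D+i\tau$ with $\tau\ne0$ to exclude.

At such a zero, $F=f/h_0$ satisfies $F=\sum_wp_wj_w^{i\tau}F(w\,\cdot)$, so $|F|^2\le\mathcal P|F|^2$. Both sides have the same integral, so equality holds everywhere. By strict convexity, $j_w^{i\tau}F(w\,\cdot)=F$ for every $w$. Then $h_0F^k$ is fixed by $\mathcal T_{D+ik\tau}$ for every $k\ge1$. For large $k$ this contradicts Proposition \ref{dolg}.
\end{proof}

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{main1}}
For $\sigma>D$ let
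$$\zeta(s)=\prod(1-\varepsilon^{-2s})^{-1},$$
where the product runs over the periodic orbits of $\Sigma(t)$. The orbits which come from cycles through $V$ correspond bijectively to the periodic orbits of the full shift on $\mathcal B$. They contribute $\sum_n\frac1n\sum_{w\in\mathcal B^n}\varepsilon(w)^{-2s}$ to $\log\zeta(s)$. This differs from \eqref{trace} by a series which converges absolutely for $\sigma>D-1$. By Proposition \ref{code}(3), the contribution of the other orbits converges absolutely for $\sigma\ge D-\eta$. Hence
$$-\frac{\zeta'}\zeta(s)-\frac{\Delta'}\Delta(s)$$
extends to a bounded holomorphic function on $\sigma\ge D-\delta$, where $\delta$ is given by Corollary \ref{strip}.

In this half-plane the only pole of $-\zeta'/\zeta$ is therefore at $D$, and it is simple with residue $1$. By \eqref{growth} and the Borel--Carath\'eodory theorem, applied to $\log\Delta$ on discs centered at $2+i\tau$, we have $\zeta'/\zeta=O(|\tau|^2)$ for $D-\delta/2\le\sigma\le2$ and $|\tau|\ge3$.

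Let $\Psi(Y)$ be the sum of $2\log\varepsilon$ over all periodic orbits and all $k\ge1$ with $\varepsilon^{2k}\le Y$. Let $\Psi_3$ be its third iterated integral from $0$. Perron's formula and a shift of the contour to $\sigma=D-\delta/2$ give
\begin{align*}
\Psi_3(Y)&=\frac1{2\pi i}\int_{\sigma=2}-\frac{\zeta'}\zeta(s)\,\frac{Y^{s+3}\,ds}{s(s+1)(s+2)(s+3)}\\
&=\frac{Y^{D+3}}{D(D+1)(D+2)(D+3)}+O(Y^{D+3-\delta/2}).
\end{align*}
Since $\Psi$ is non-decreasing, $\Psi(Y)$ lies between the backward and forward third difference quotients of $\Psi_3$ with step $Y^{1-\delta/8}$. Thus
$$\Psi(Y)=Y^D/D+O(Y^{D-\delta/8}).$$
The terms with $k\ge2$ contribute $O(Y^{D/2}\log Y)$. By partial summation, the number of orbits with $\varepsilon^2\le Y$ is $\Li(Y^D)+O(Y^{D-\delta/8})$. Taking $Y=X^2$ proves the theorem. \qed

\subsection{Proof of Theorem \ref{main2}}
By the ergodic decomposition, it suffices to consider ergodic measures $\mu$. We start with an observation. Let $\mathcal F$ be a family of words with $\sum_{\mathcal F}\rho^s<\infty$, and suppose that, with positive probability, $\omega_{[0,n)}\in\mathcal F$ for infinitely many $n$. Then $h(\mu)\le s\chi(\mu)$. Otherwise the Shannon--McMillan--Breiman and Birkhoff theorems would give $\mu[\omega_{[0,n)}]\le\rho(\omega_{[0,n)})^s$ for almost every $\omega$ and all large $n$, contradicting the Borel--Cantelli lemma. Taking $\mathcal F=\mathcal F_t$, we get $h(\mu)\le D\chi(\mu)$.

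Suppose that almost no sequence has a free position. Then there is $R$ such that, with probability greater than $1/2$, the origin lies in a critical subword with radius in $[N,R]$. By the ergodic theorem, $\omega_{[0,n)}$ is almost surely bad for all large $n$. Lemma \ref{bad} gives $h(\mu)<D\chi(\mu)$.

In the remaining case, almost every sequence defines a bi-infinite path in $G$. By recurrence, this path stays in one component. If it almost surely avoids $V$, then Proposition \ref{code}(3) again gives $h(\mu)<D\chi(\mu)$.

So a measure with $h(\mu)=D\chi(\mu)$ gives positive mass to the set of sequences in which $0$ is free with vertex $V$. Inducing on this set is a bijection from the ergodic measures which charge it to the ergodic measures $\bar\mu$ on $\mathcal B^\Z$ with integrable word length. The sum of $2\log[\omega_i;\omega_{i+1},\dots]$ along one word is $-\log j$. By the formulas of Abramov and Kac, $h(\mu)=D\chi(\mu)$ is therefore equivalent to
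$$h(\bar\mu)+D\int\log j\,d\bar\mu=0=P(D).$$
This holds exactly when $\bar\mu$ is the natural extension of the equilibrium state $\nu$. The word length is $\nu$-integrable by Proposition \ref{code}(2), so there is exactly one such $\mu$. \qed

\end{document}
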